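\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\d{\mathrm d}
\def\m{\mathsf m}
\def\E{\mathcal E}
\def\I{\mathcal I}
\def\Lat{\mathcal L}
\def\eps{\varepsilon}
\def\SL{\mathsf{SL}}
\def\Leb{\mathrm{Leb}}
\def\sys{\mathrm{sys}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Averaged commutators and mixing for the BCZ map\\
and other sections of horocycle flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a criterion, based on a shearing argument, for a transformation isomorphic
to a family of its own induced maps to be mixing of all orders. It applies to the
return of the horocycle flow to the configurations with a short horizontal vector. In
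particular, the Boca--Cobeli--Zaharescu map is mixing of all orders, which settles the
questions of mixing and rigidity left open by Cheung and Quas. The same holds for its
analogues on strata of translation surfaces, for every ergodic $\SL(2,\R)$-invariant
probability measure. For the BCZ map, we also show that the correlations of Lipschitz
functions are $O(n^{-\kappa/\log\log n})$.
\end{abstract}

\textbf{2020 Mathematics Subject Classification:} 37A25, 37A17, 37D40, 11B57.

\smallskip

\textbf{Keywords:} Commutator methods, mixing, horocycle flow, BCZ map, Farey
fractions, translation surfaces.

%--------------------------------------------------------------------------------------
\section{Introduction}
%--------------------------------------------------------------------------------------

The commutation relation between the geodesic and the horocycle flows is the basic
tool in the study of smooth time changes of the latter \cite{FU12,Mar77,Tie15}. After a
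time change, the commutator of the two generators involves a function with no definite
sign. R. Tiedra de Aldecoa \cite{Tie15} dealt with this by averaging along the
dynamics: the commutator becomes a Birkhoff sum, and only its mean has to be positive.
A similar Birkhoff sum appears here for Poincar\'e maps. These are singular time changes, whose clock
is concentrated on a hypersurface, and in general they do not inherit mixing from the
flow.

The main example is the map of F. Boca, C. Cobeli and A. Zaharescu \cite{BCZ01},
\begin{equation}\label{eq_BCZ}
T(a,b):=\Big(b,\Big\lfloor\frac{1+a}b\Big\rfloor b-a\Big),\qquad
0<a,b\le1,\quad a+b>1,
\end{equation}
which preserves the measure $2\,\d a\,\d b$ and generates the denominators of the Farey
fractions. Questions on its ergodic properties were raised in \cite{BZ06}. J. Athreya
and Y. Cheung \cite{AC14} identified it with a Poincar\'e map of the horocycle flow on
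the space of lattices, and deduced that it is ergodic with zero entropy. Y. Cheung and
A. Quas \cite{CQ24} proved that it is weakly mixing, and left open whether it is mixing
and whether it is rigid.

Section \ref{Sec_com} contains the abstract method. For a Poincar\'e map, the commutator
is carried by the boundary of the section, and its Birkhoff sum counts the passages of
an orbit near that boundary. This count remains random in the limit, so the uniform
convergence used in \cite{Tie15} is not available. We replace it by a second moment
estimate, and we obtain a criterion for mixing of all orders (Theorem
\ref{thm_abstract}). The other sections are applications, to general sections of
horocycle flows in Section \ref{Sec_horo} and to the BCZ map in Sections \ref{Sec_BCZ}
and \ref{Sec_rate}.

Theorem \ref{thm_horo} concerns an arbitrary ergodic $\SL(2,\R)$-invariant random
discrete subset of the plane with finite intensity. It states that the first return of
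the horocycle flow to the configurations meeting $(0,1]\times\{0\}$ is mixing of all
orders. This covers the saddle connections of translation surfaces (Corollary
\ref{cor_strata}), for which, as far as we know, only weak mixing for lattice surfaces
was available \cite{Art25}. Theorem \ref{thm_BCZ} is the case of the map \eqref{eq_BCZ}.
It answers both questions of \cite{CQ24}, and it implies that distant gaps between Farey
fractions are asymptotically independent (Corollary \ref{cor_Farey}). Theorem
\ref{thm_rate} gives for this map the rate of mixing $n^{-\kappa/\log\log n}$. We do not
determine the spectral type.

%--------------------------------------------------------------------------------------
\section{Averaged commutators for self-induced transformations}\label{Sec_com}
%--------------------------------------------------------------------------------------

Let $(Z,\nu)$ be a standard probability space. Set $\Omega:=Z\times(0,1]$,
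$\mu:=\nu\otimes\Leb$ and $\rho(z,r):=r$. For $\lambda\in(0,1]$, set
$$
\Omega_\lambda:=\{\rho\le\lambda\}\qquad\hbox{and}\qquad D_\lambda(z,r):=(z,\lambda r).
$$
Then $D_\lambda:\Omega\to\Omega_\lambda$ is a bijection which multiplies measures by
$\lambda$, and $\|f\circ D_\lambda-f\|_1\to0$ as $\lambda\nearrow1$ for each bounded
$f$. Let $T$ be an invertible ergodic measure-preserving transformation of
$(\Omega,\mu)$. We write $T_\lambda$ for its first return map to $\Omega_\lambda$, and
$\rho_j:=\rho\circ T^j$. Recall that $T$ is mixing of all orders if, for each $k$ and
all bounded $f_0,\ldots,f_k$,
\begin{equation}\label{eq_mixing}
\I:=\int\prod_{i=0}^kf_i\circ T^{n_i}\,\d\mu\longrightarrow\prod_{i=0}^k\int f_i\,\d\mu
\end{equation}
when $0=n_0<\cdots<n_k$ and all the gaps $n_{i+1}-n_i$ tend to infinity.

Throughout this section we make the following assumption.

\begin{Assumption}\label{ass_T}
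\begin{enumerate}
\item[(i)] For each $\lambda\in(0,1]$, one has
$T_\lambda\circ D_\lambda=D_\lambda\circ T$ almost everywhere.
\item[(ii)] For each $\delta>0$, there exist $G\subset\Omega$ with $\mu(G)\ge1-\delta$
and $\eps_0,C>0$ such that
$$
\sum_{0<|j|\le m}\mu\big(G\cap\{|\rho_j-\rho|\le\eps\}\big)
\le4\eps\big((1+\delta)m+C\big),\qquad m\ge1,\quad0<\eps\le\eps_0.
$$
\end{enumerate}
\end{Assumption}

Condition (ii) says that, off a small set, the sequence $(\rho_j)$ has no more close
pairs than a sequence of independent uniform variables. We use the counting functions
$$
W_{n,\eps}(y,\lambda):=\#\{1\le j\le n\mid\lambda-\eps<\rho_j(y)\le\lambda\}
\qquad\hbox{and}\qquad
J_n^\eps(y):=W_{n,\eps}(y,1).
$$
The generator of the dilations $D_\lambda$ plays the role of the conjugate operator of
\cite{Tie15}. The Birkhoff sum $J_n^\eps$, whose mean is $n\eps$, plays the role of the
averaged commutator, as the first lemma shows.

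\begin{Lemma}[Commutation relation]\label{lem_com}
Let $|f_i|\le1$, $k\ge1$, $0=n_0<\cdots<n_k=n$ and $\eps\in(0,1)$. Then
$$
\bigg|\I-\int\prod_{i=0}^kf_i\big(T^{n_i+J^\eps_{n_i}(y)}y\big)\,\d\mu(y)\bigg|
\le\sum_{i=0}^k\|f_i\circ D_{1-\eps}-f_i\|_1+8k\eps\sqrt n.
$$
\end{Lemma}

\begin{proof}
Let $\lambda:=1-\eps$. Replacing each $f_i$ by $f_i\circ D_\lambda$ changes $\I$ by at
most the sum on the right. By Assumption \ref{ass_T}(i), the new integral equals
$\lambda^{-1}\int_{\Omega_\lambda}\prod_if_i\circ T_\lambda^{n_i}\,\d\mu$. The factor
$\lambda^{-1}$ and the set $\Omega\setminus\Omega_\lambda$ account for an error of at
most $2\eps$.

Let $M:=\lceil\sqrt n\,\rceil$. Suppose that $y\in\Omega_\lambda$, that
$J_n^\eps(y)\le M$, and that $\rho_j(y)\le\lambda$ for $n_i<j\le n_i+M$ and
$1\le i\le k$. Then the $n_i$-th return of $y$ to $\Omega_\lambda$ occurs exactly at time
$n_i+J^\eps_{n_i}(y)$. The last two conditions fail on a set of measure at most
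$n\eps/M+kM\eps$, which gives the claim.
\end{proof}

Next, we extract what we need from Assumption \ref{ass_T}(ii). We write $|\cdot|$ for
the measure $\mu\otimes\Leb$ on $\Omega\times(0,1]$.

\begin{Lemma}\label{lem_moment}
If $n\to\infty$ and $n\eps\to s\in(0,\infty)$, then
$$
\limsup\big|\{W_{n,\eps}=0\}\big|\le\frac1{1+s}\qquad\hbox{and}\qquad
\liminf\big|\{W_{n,\eps}=1\}\big|\ge s-s^2.
$$
\end{Lemma}

\begin{proof}
Fix $\delta$ and $G$ as in Assumption \ref{ass_T}(ii). Write $W:=W_{n,\eps}$, and let
$W'\le W$ count only the indices $j$ with $T^jy\in G$. We integrate over
$\Omega\times\R$, noting that $W$ vanishes unless $0<\lambda<1+\eps$. One has
$\int W'=n\eps\mu(G)$, and
\begin{align*}
\int W'(W-1)
&=\sum_{0<|j|<n}(n-|j|)\int_G\big(\eps-|\rho_j-\rho|\big)_+\,\d\mu\\
&=\sum_{m=1}^{n-1}\int_0^\eps\sum_{0<|j|\le m}
\mu\big(G\cap\{|\rho_j-\rho|\le u\}\big)\,\d u
\le(1+\delta)n^2\eps^2+2Cn\eps^2.
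\end{align*}
Since $(W')^2\le W'+W'(W-1)$, the Cauchy--Schwarz inequality gives
$$
\liminf\big|\{W\ge1\}\big|\ge\frac{(1-\delta)^2s^2}{s+(1+\delta)s^2}.
$$
Since $1_{\{W=1\}}\ge W'-W'(W-1)$, one also has
$\liminf|\{W=1\}|\ge(1-\delta)s-(1+\delta)s^2$. Now let $\delta\searrow0$.
\end{proof}

The following lemma is an abstract version of the argument of \cite{CQ24}, in which one
compares the eigenfunctions of two nearby induced maps.

\begin{Lemma}\label{lem_weak}
The transformation $T$ is weakly mixing.
\end{Lemma}

\begin{proof}
Let $F\circ T=\zeta F$ with $|F|=1$. Set $F_\lambda(y):=F(D_\lambda^{-1}T^jy)$, where
$j\ge1$ is the first index with $\rho_j(y)\le\lambda$. By Assumption \ref{ass_T}(i),
$F_\lambda(Ty)$ equals $\zeta F_\lambda(y)$ if $\rho_1(y)\le\lambda$, and $F_\lambda(y)$
otherwise. Hence, for $\lambda>\eps$, the function
$Q:=F_\lambda\overline{F_{\lambda-\eps}}$ satisfies
$Q\circ T^n=\zeta^{W_{n,\eps}(\cdot,\lambda)}Q$. It follows that
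$$
\int_\eps^1\big\|\zeta^{W_{n,\eps}(\cdot,\lambda)}-1\big\|_1\,\d\lambda
\le2\int_\eps^1\|F_\lambda-F_{\lambda-\eps}\|_1\,\d\lambda.
$$
The function $(y,\lambda)\mapsto F_\lambda(y)$ is bounded and measurable, so the
right-hand side tends to $0$ with $\eps$ by continuity of translations in $L^1$. Taking
$\eps=1/(2n)$, we get $|\zeta-1|/4\le0$ from Lemma \ref{lem_moment}.
\end{proof}

Our substitute for a strict Mourre estimate is the statement that the nondecreasing
function
$$
J(s):=J_n^{s/n},\qquad0\le s\le n,
$$
rarely stays constant on a long interval.

\begin{Lemma}[Growth of the averaged commutator]\label{lem_growth}
For all $L,\tau>0$, one has
$$
\limsup_{n\to\infty}\,\sup_{0\le s\le L}\mu\{J(s+\tau)=J(s)\}\le11/\tau.
$$
\end{Lemma}

\begin{proof}
Let $m:=\lfloor n/2\rfloor$ and $E:=\{\rho_j\le1-\tau/n\hbox{ for }1\le j\le m\}$.

Take first $\lambda=1-s/n$ and $y\in\Omega_\lambda$ with $J(s+\tau)=J(s)\le n/2$. The
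first $m$ returns of $y$ to $\Omega_\lambda$ occur by time $n$, and at each of them
$\rho\le\lambda-\tau/n\le\lambda(1-\tau/n)$. Thus $y\in D_\lambda E$ by Assumption
\ref{ass_T}(i). As $J(s)$ has mean $s$, we obtain
$$
\mu\{J(s+\tau)=J(s)\}\le\mu(E)+3s/n.
$$

Take now any $\lambda\in[1/2,1]$ and $y\in D_\lambda E$. At each of the first $m$ returns
of $y$ to $\Omega_\lambda$ one has $\rho\le\lambda-\tau/(2n)$, so that
$W_{m,\tau/(2n)}(y,\lambda)=0$. Integrating in $\lambda$ gives
$\frac38\mu(E)\le|\{W_{m,\tau/(2n)}=0\}|$. By Lemma \ref{lem_moment}, the upper limit of
the right-hand side is at most $4/\tau$.
\end{proof}

\begin{Theorem}[Mixing criterion]\label{thm_abstract}
If $T$ satisfies Assumption \ref{ass_T}, then $T$ is mixing of all orders.
\end{Theorem}

\begin{proof}
We prove \eqref{eq_mixing} by induction on $k$, the case $k=0$ being trivial. By the
induction hypothesis, we may assume that $\int f_k\,\d\mu=0$. We also take the $f_i$ real
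with $|f_i|\le1$, and we set $\gamma_i(j):=\int f_i\cdot f_i\circ T^j\,\d\mu$ and
$n:=n_k$. Fix $\tau\ge1$ and integers $M,P\ge1$, and let $L:=M/\tau$.

(i) The number $\I$ does not change if all the $f_i$ are replaced by $f_i\circ T^p$. Apply
Lemma \ref{lem_com} to these functions with $\eps=s/n$, and let $\mathrm{Err}$ be the
supremum of the resulting errors over $0\le p<P$ and $0<s\le L$. Then, up to an error
$\mathrm{Err}$, the number $\I$ equals
$$
\int\d\mu(y)\,\frac1P\sum_{p=0}^{P-1}f_0(T^py)\,\frac1L\int_0^L\d s\,
\prod_{i=1}^kf_i\big(T^{n_i+j_i(s)+p}y\big),\qquad j_i(s):=J_{n_i}^{s/n}(y).
$$
The shifts $j_i(s)$ depend on $y$, but not on $p$. The Cauchy--Schwarz inequality in
$(y,p)$ bounds the square of this expression by
\begin{equation}\label{eq_CS}
\int\d\mu(y)\,\frac1{L^2}\int_0^L\!\!\int_0^L\d s\,\d s'\,R_{j(s),j(s')}(y),
\end{equation}
where, for $j,j'\in\Z^k$,
$$
R_{j,j'}:=\frac1P\sum_{p=0}^{P-1}\prod_{i=1}^k
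\big(f_i\circ T^{j_i}\cdot f_i\circ T^{j'_i}\big)\circ T^{n_i+p}.
$$
The set $\{J(L)>M\}$ contributes at most $1/\tau$ to \eqref{eq_CS}. On its complement,
all the shifts lie in $[0,M]$. So we may replace $R_{j,j'}$ there by
$\prod_i\gamma_i(j_i-j'_i)$, at the cost of
$$
\Sigma:=\sum_{j,j'\in\{0,\ldots,M\}^k}
\Big\|R_{j,j'}-\prod_{i=1}^k\gamma_i(j_i-j'_i)\Big\|_1.
$$

(ii) Suppose that $J(L)\le M$, and let $\ell_q$ be the length of the interval
$\{s\in[0,L]\mid J(s)=q\}$. Since $j_k=J$ and $|\gamma_i|\le1$, the remaining double
average is at most
$$
\frac1{L^2}\sum_{q,q'=0}^M\ell_q\ell_{q'}|\gamma_k(q-q')|
\le\frac1L\sum_{q'}(\ell_{q'}-\tau)_++\frac\tau L\sum_{|q|\le M}|\gamma_k(q)|.
$$
Moreover, $\sum_{q'}(\ell_{q'}-\tau)_+\le\Leb\{s\in[0,L]\mid J(s+\tau)=J(s)\}$.
Altogether,
\begin{equation}\label{eq_key}
|\I|\le\mathrm{Err}+\bigg(\frac1\tau+\Sigma+\sup_{s\le L}\mu\{J(s+\tau)=J(s)\}
+\frac{\tau^2}M\sum_{|q|\le M}|\gamma_k(q)|\bigg)^{1/2}.
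\end{equation}

(iii) Let the gaps $n_{i+1}-n_i$ tend to infinity. Then $\mathrm{Err}\to0$, and Lemma
\ref{lem_growth} controls the supremum. For $\Sigma$, expand the square of the $L^2$-norm
of $R_{j,j'}-\prod_i\gamma_i(j_i-j'_i)$. Only the $k$ times $n_1,\ldots,n_k$ occur, so the
induction hypothesis applies to each term. The limit is the variance, in
$L^2(\mu^{\otimes k})$, of the ergodic average of length $P$ of
$\bigotimes_i(f_i\circ T^{j_i}\cdot f_i\circ T^{j'_i})$ under $T\times\cdots\times T$. It
tends to $0$ as $P\to\infty$, by Lemma \ref{lem_weak}. By the same lemma, the last term in
\eqref{eq_key} then tends to $0$ as $M\to\infty$. We are left with
$\limsup|\I|^2\le12/\tau$, and $\tau$ is arbitrary.
\end{proof}

Moving the initial point so as to slide the final point along its orbit is the shearing
argument of B. Marcus \cite{Mar77,Mar78}. Here the orbit is run through with the irregular
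weights $\ell_q$, which may be correlated with the observables. Step (ii) needs only an
upper bound on these weights, because weak mixing is already known. In this respect it is
close to the criterion of D. Ornstein \cite{Orn72}, which deduces mixing from weak mixing
and an upper bound on correlations.

%--------------------------------------------------------------------------------------
\section{Sections of horocycle flows}\label{Sec_horo}
%--------------------------------------------------------------------------------------

Consider an ergodic measure-preserving Borel action of $\SL(2,\R)$ on a standard
probability space $(X,\m)$, and set
$$
h_t:=\begin{pmatrix}1&0\\-t&1\end{pmatrix},\qquad
d_a:=\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix},\qquad
u_r:=\begin{pmatrix}1&r\\0&1\end{pmatrix}.
$$
The horocycle flow $\{h_t\}_{t\in\R}$ is ergodic by the Mautner phenomenon \cite{BM00}. We
work in the setting of the Siegel measures of W. Veech \cite{Vee98}.

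\begin{Assumption}\label{ass_Lambda}
The map $x\mapsto\Lambda_x$ is a Borel map from $X$ to the nonempty locally finite subsets
of $\R^2$ not containing $0$. It satisfies $\Lambda_{gx}=g\Lambda_x$ for
$g\in\SL(2,\R)$, and $\int\#(\Lambda_x\cap B)\,\d\m(x)<\infty$ for each bounded Borel set
$B$.
\end{Assumption}

Our object is the first return map $T$ of the horocycle flow to the section
$$
\Omega:=\big\{x\in X\mid\Lambda_x\hbox{ meets }(0,1]\times\{0\}\big\}.
$$
Keeping only the first point of $\Lambda_x$ on each ray from the origin affects neither
$\Omega$ nor Assumption \ref{ass_Lambda}, and we do so from now on. By invariance, there
is $c\in(0,\infty)$ with $\int\#(\Lambda_x\cap B)\,\d\m=c\,\Leb(B)$.

One has $h_tx\in\Omega$ if and only if $t$ is the slope of a vector
$w=(w_1,w_2)\in\Lambda_x$ with $0<w_1\le1$. By Birkhoff's theorem for rational $a$, and by
monotonicity in $a$, almost every $x$ satisfies
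\begin{equation}\label{eq_Birkhoff}
\lim_{t\to\infty}\frac1t\,\#\{w\in\Lambda_x\mid0<w_1\le a,~0<\pm w_2/w_1\le t\}
=\frac{ca^2}2\qquad\hbox{for all }a>0.
\end{equation}
The set $X_0$ of such $x$ is invariant under $h_t$ and $d_a$, and we replace $\Omega$ by
$\Omega\cap X_0$. For $y\in\Omega$, we write $T^jy=h_{t_j(y)}y$ for the successive returns,
with $t_0=0$. Then $t_j/j\to2/c$ as $j\to\pm\infty$.

We first recall the construction of the Palm measure. Let $e_1:=(1,0)$ and
$Z:=\{x\in X_0\mid e_1\in\Lambda_x\}$.

\begin{Lemma}\label{lem_Palm}
There is a probability measure $\nu$ on $X$, carried by $Z$ and invariant under all $u_r$,
such that for each Borel function $F\ge0$
$$
\int\sum_{w\in\Lambda_x,\,w_1>0}F(x,w)\,\d\m(x)
=c\int_\R\d t\int_0^\infty a\,\d a\int\d\nu(z)\,F\big(h_{-t}d_az,(a,at)\big).
$$
\end{Lemma}

\begin{proof}
For $w\ne0$, choose $g_w\in\SL(2,\R)$ with $g_we_1=w$. The measure on $X\times\SL(2,\R)$
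given by
$$
\Phi\mapsto\int\d\m(x)\sum_{w\in\Lambda_x}\int_\R\d r\,\Phi(x,g_wu_r)
$$
does not depend on this choice. It is invariant under $(x,g)\mapsto(g'x,g'g)$ and under
$(x,g)\mapsto(x,gu_r)$, and its second marginal is the Haar measure $c\,\d w\,\d r$. In the
coordinates $(z,g):=(g^{-1}x,g)$, it is invariant under left translations of $g$ alone. So
it is the product of a probability measure $\nu$, carried by $\{e_1\in\Lambda_z\}$, with
that Haar measure. Since $\SL(2,\R)$ is unimodular, the second invariance says that $u_r$
preserves $\nu$. The formula follows with $g_{(a,at)}=h_{-t}d_a$. Applied to the indicator
function of $X\setminus X_0$, it gives $\nu(X_0)=1$.
\end{proof}

We identify $Z\times(0,1]$ with $\Omega$ through $(z,r)\mapsto d_{\sqrt r}\,z$. Then $\rho$
is the squared length of the horizontal vector, $D_\lambda=d_{\sqrt\lambda}$, and Lemma
\ref{lem_Palm} shows that $\m=\frac c2\,\mu\otimes\d t$ in flow boxes over $\Omega$. Thus
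$\mu$ is the probability measure induced by $\m$ on the section, and the horocycle flow is
a special flow over $(T,\mu)$. In particular, $T$ preserves $\mu$ and is ergodic.

The estimate on close pairs comes from the shears $u_r$. They fix $e_1$, and they move a
vector of height $w_2$ horizontally at speed $w_2$.

\begin{Lemma}[Close pairs]\label{lem_pairs}
For each $\delta>0$, there exist $Z'\subset Z$ with $\nu(Z')\ge1-\delta$ and $\eps_0>0$
such that, for all $0<\eps\le\eps_0$ and $H>0$,
$$
\int_{Z'}\#\{w\in\Lambda_z\mid|w_1-1|\le\eps,~0<|w_2|\le H\}\,\d\nu(z)
\le4(1+\delta)c\,\eps H.
$$
\end{Lemma}

\begin{proof}
The integral of $1/|q|$ over $S:=\{(p,q)\mid1\le|q|\le2,~|p-1|\le|q|/8\}$ is $1/2$. Choose
a continuous $\psi\ge0$, supported in $\{|p-1|\le1/2,~1/2\le|q|\le3\}$, such that
$\psi\ge1/|q|$ on a neighbourhood of $S$ and $\int\psi<(1+\delta)/2$. Set
$$
\Psi_Y(z):=\sum_{w\in\Lambda_z}\psi(w_1,w_2/Y).
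$$
For $z\in Z$, \eqref{eq_Birkhoff} implies that the measures
$Y^{-1}\sum_w\delta_{(w_1,w_2/Y)}$ converge vaguely to $c\,\Leb$ on $\{p>0,~q\ne0\}$. The
functions $\psi\circ u_r$ with $|r|\le1/8$ are equicontinuous and supported in a common
compact subset of this domain. Hence $\Psi_Y(u_{r/Y}z)/Y\to c\int\psi$ uniformly in
$|r|\le1/8$. So, for $Y_0$ large, the set
$$
Z_1:=\big\{z\in Z\mid\Psi_Y(u_{r/Y}z)\le(1+\delta)cY/2
\hbox{ for all }Y\ge Y_0,~|r|\le1/8\big\}
$$
has measure at least $1-\delta/2$.

Let $N_Y(z)$ count the $w\in\Lambda_z$ with $|w_1-1|\le\eps$ and $Y<|w_2|\le2Y$. A vector
$w=(p,qY)\in\Lambda_z$ contributes to $N_Y(u_{r/Y}z)$ for a set of $r\in[-1/8,1/8]$ of
length at most $2\eps/|q|$, and only if $(p,q)$ is within $\eps$ of $S$. Thus, for small
$\eps$,
$$
4\int_{-1/8}^{1/8}N_Y(u_{r/Y}z)\,\d r\le8\eps\,\Psi_Y(z).
$$
If $Y\ge Y_0$ and $u_{r/Y}z\in Z_1$ for some $|r|\le1/8$, then
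$\Psi_Y(z)\le(1+\delta)cY/2$. The invariance of $\nu$ therefore gives
$$
\int_{Z_1}N_Y\,\d\nu
=\int\d\nu(z)\;4\int_{-1/8}^{1/8}\big(1_{Z_1}N_Y\big)(u_{r/Y}z)\,\d r
\le4(1+\delta)c\,\eps Y.
$$
Summing over the numbers $Y=H/2,H/4,\ldots$ which are at least $Y_0$, we obtain the stated
bound for the vectors with $|w_2|>2Y_0$.

For given $z$, the set $u_r\Lambda_z$ contains a vector $(1,w_2)$ with $w_2\ne0$ only for
countably many $r$. By invariance, $\Lambda_z$ contains no such vector for $\nu$-almost
every $z$. So, if $\eps_0$ is small, the set of $z$ for which some $w\in\Lambda_z$
satisfies $|w_1-1|\le\eps_0$ and $0<|w_2|\le2Y_0$ has measure at most $\delta/2$. We
remove it from $Z_1$ to get $Z'$.
\end{proof}

\begin{Theorem}[Mixing of the return map]\label{thm_horo}
Under Assumption \ref{ass_Lambda}, the return map $T$ is mixing of all orders.
\end{Theorem}

\begin{proof}
We check Assumption \ref{ass_T}. Since $d_ah_t=h_{t/a^2}d_a$, the map $d_{\sqrt\lambda}$
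sends horocycles to horocycles and preserves their orientation. It also sends $\Omega$
onto $\Omega_\lambda$. This proves (i).

For (ii), take $\delta\in(0,1)$ and $Z'$ as in Lemma \ref{lem_pairs}. Let $G$ be the set of
$y=d_az\in\Omega$ with $z\in Z'$, $a\ge\delta$ and $|t_j(y)|\le2(1+\delta)|j|/c+C$ for all
$j$. Then $\mu(G)\ge1-3\delta$ if $C$ is large. Each $j\ne0$ corresponds to a distinct
$w\in\Lambda_z$ with $w_1>0$, $\rho_j(y)=a^2w_1^2$ and $w_2=a^2w_1t_j(y)\ne0$. If $y\in G$,
$0<|j|\le m$ and $|\rho_j(y)-a^2|\le\eps$, with $\eps$ small in terms of $\delta$, then
$$
|w_1-1|\le\frac{(1+\delta)\eps}{2a^2}\qquad\hbox{and}\qquad
|w_2|\le(1+\delta)a^2\Big(\frac{2(1+\delta)m}c+C\Big).
$$
We apply Lemma \ref{lem_pairs} for each $a\in[\delta,1]$ and integrate in $a$. This bounds
the sum in (ii) by $4\eps(1+\delta)^3\big((1+\delta)m+cC/2\big)$. As $\delta$ is arbitrary,
(ii) holds, and Theorem \ref{thm_abstract} applies.
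\end{proof}

Let $X$ be a stratum of translation surfaces of area one, and let $\Lambda_x$ be the set of
holonomy vectors of the saddle connections of $x$. The function $\#(\Lambda_x\cap B)$ is
integrable for each bounded $B$ and each ergodic $\SL(2,\R)$-invariant probability measure
\cite{EM01,Vee98}. So Assumption \ref{ass_Lambda} holds.

\begin{Corollary}[Translation surfaces]\label{cor_strata}
For each ergodic $\SL(2,\R)$-invariant probability measure on a stratum, the first return
of the horocycle flow to the surfaces with a horizontal saddle connection of length at most
$1$ is mixing of all orders.
\end{Corollary}

For lattice surfaces, these sections were used in \cite{ACL15,UW16} to compute the
distribution of gaps between slopes, and weak mixing is due to A. Artiles \cite{Art25}. In
the same case, C. Burrin and S. Fairchild \cite{BF22} obtain bounds on close pairs from a
second moment formula. Lemma \ref{lem_pairs} needs only a first moment, which is why
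Corollary \ref{cor_strata} covers all the invariant measures, including those of
Masur--Veech.

The proof uses the invariance of the section under the shears $u_r$. Transversals in
compact quotients of $\SL(2,\R)$ lack this invariance, and their commutator takes both
signs. We do not treat them here.

%--------------------------------------------------------------------------------------
\section{The BCZ map and Farey fractions}\label{Sec_BCZ}
%--------------------------------------------------------------------------------------

Let $X:=\SL(2,\R)/\SL(2,\Z)$ be the space of unimodular lattices with its Haar measure, and
let $\Lambda_x$ be the set of primitive vectors of $x$. Assumption \ref{ass_Lambda} holds
with $c=6/\pi^2$ by Siegel's mean value formula. To a point $y=(a,b)$ of the triangle in
\eqref{eq_BCZ}, associate the lattice
$$
\Lat_y:=\Z\,(a,0)+\Z\,(b,1/a).
$$
By \cite[Thm.~1.1]{AC14}, this identifies the triangle with the section, the return time
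with $1/(ab)$ and the return map with \eqref{eq_BCZ}. The measure $\nu$ is the uniform
measure on the closed orbit $\{u_\theta\Z^2\}$. Since $\Lat_y=d_au_{b/a}\Z^2$, one gets
$\mu=2\,\d a\,\d b$. Theorem \ref{thm_horo} thus gives the following result.

\begin{Theorem}[Mixing of the BCZ map]\label{thm_BCZ}
The map \eqref{eq_BCZ} is mixing of all orders. In particular, it is not rigid.
\end{Theorem}

Let $(r_j)_{j\in\Z}$ be the increasing sequence of the fractions with denominator at most
$Q$, with $r_0=0$ and $r_{N(Q)}=1$. The normalised gaps $g_j:=Q^2(r_{j+1}-r_j)$ have a limit
distribution $\mathsf H$ as $Q\to\infty$, found by R. R. Hall \cite{Hal70}. It is the law
of $1/(ab)$ under $\mu$.

\begin{Corollary}[Distant Farey gaps]\label{cor_Farey}
Let $\varphi_0,\ldots,\varphi_k$ be bounded and continuous, and let $0=n_0<\cdots<n_k$. When
all the gaps $n_{i+1}-n_i$ tend to infinity, one has
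$$
\lim_{Q\to\infty}\frac1{N(Q)}\sum_{j=1}^{N(Q)}\prod_{i=0}^k\varphi_i(g_{j+n_i})
\longrightarrow\prod_{i=0}^k\int\varphi_i\,\d\mathsf H.
$$
\end{Corollary}

\begin{proof}
Let $q_j$ be the denominator of $r_j$, and let $y_j:=(q_j/Q,q_{j+1}/Q)$. Then
$Ty_j=y_{j+1}$, and $g_j$ is the value of $1/(ab)$ at $y_j$ \cite{BCZ01}. The pairs
$(q_j,q_{j+1})$ with $1\le j\le N(Q)$ are the coprime pairs in the triangle dilated by $Q$,
so the $y_j$ equidistribute with respect to $\mu$. The powers of $T$ are continuous almost
everywhere. Hence the limit in $Q$ is the integral \eqref{eq_mixing} with
$f_i(a,b)=\varphi_i(1/(ab))$.
\end{proof}

The joint limit distribution of a fixed number of consecutive gaps was obtained in
\cite{ABCZ01}. Corollary \ref{cor_Farey} describes its behaviour at large separations.

%--------------------------------------------------------------------------------------
\section{Decay of correlations for the BCZ map}\label{Sec_rate}
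%--------------------------------------------------------------------------------------

We now estimate each term of \eqref{eq_key} for the map \eqref{eq_BCZ}. The letters $C$ and
$\kappa$ denote positive absolute constants which may change from line to line, and $N$ is a
large parameter. The norm $\|f\|_{\rm Lip}$ is the sum of $\sup|f|$ and of the Lipschitz
constant of $f$ on the triangle.

Under $\mu$, the number $\theta:=b/a$ is uniform modulo $1$ and independent of $a$, and
$$
\Lat_y=\big\{\big(a(m+q\theta),q/a\big)\mid m,q\in\Z\big\}.
$$
The primitive vectors with abscissa in $(0,1]$ are $(a_j,a_jt_j)$, where
$T^jy=(a_j,a_{j+1})$ and $t_{j+1}-t_j\ge1$. We write $\sys_y(s)$ for the length of a
shortest nonzero vector of $d_s\Lat_y$.

Outside a set of measure $O(1-\lambda)$, one has $D_\lambda(a,b)=\sqrt\lambda\,(a,b)$. Also,
$T^pD_\lambda y=D_\lambda T^py$ unless the orbit of $D_\lambda y$ leaves $\Omega_\lambda$
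within $p$ steps. Therefore
\begin{equation}\label{eq_Lip}
\|f\circ T^p\circ D_{1-\eps}-f\circ T^p\|_1\le C(p+1)\eps\|f\|_{\rm Lip},\qquad
p\ge0,\quad\eps\le1/2.
\end{equation}

We begin with ergodic averages. We use the following case of a theorem of M. Ratner
\cite{Rat87}, in which $k_\beta$ is the rotation of angle $\beta$. If $\varphi\in L^2(X)$ has
mean zero, $\|\varphi\|_2\le B$ and $\|\varphi\circ k_\beta-\varphi\|_2\le B|\beta|^{1/6}$
for all $\beta$, then $|\langle\varphi\circ h_t,\varphi\rangle|\le CB^2(1+|t|)^{-\kappa}$.

\begin{Lemma}\label{lem_erg}
Let $F:=f_1\cdot f_2\circ T^j$ with $j\ge0$ and
$\|f_1\|_{\rm Lip},\|f_2\|_{\rm Lip}\le1$. Then, for each $P\ge1$,
$$
\Big\|\frac1P\sum_{p=0}^{P-1}F\circ T^p-\int F\,\d\mu\Big\|_1\le C(1+j)P^{-\kappa}
\qquad\hbox{and}\qquad\mu\{t_P>4P\}\le CP^{-\kappa}.
$$
\end{Lemma}

\begin{proof}
Set $\widetilde F(x):=F(h_tx)$ if $h_tx\in\Omega$ for some $t\in[0,1)$, necessarily unique,
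and $\widetilde F(x):=0$ otherwise. Let $\Delta_R:=\{0<w_1\le1,~0\le w_2<Rw_1\}$. The
function $\widetilde F$ vanishes unless $\Lambda_x$ meets $\Delta_1$. In that case, it is a
Lipschitz function of the abscissas of the first $j+2$ vectors of
$\Lambda_x\cap\Delta_\infty$, ordered by slope.

Let $R\ge2$. By Markov's inequality for $t_{j+1}$, these vectors lie in $\Delta_R$ except on a
set of measure $O((1+j)/R)$. By Siegel's formula, $k_\beta$ moves no vector of $\Lambda_x$
into or out of $\Delta_1$ or $\Delta_R$, except on a set of measure $O(R^2|\beta|)$. Within
$\Delta_R$, it preserves the order of the slopes and changes the abscissas by $O(R|\beta|)$.
Taking $R=|\beta|^{-1/3}$ for small $\beta$, we get
$\|\widetilde F\circ k_\beta-\widetilde F\|_2^2\le C(1+j)|\beta|^{1/3}$. Ratner's theorem then
gives
$$
\Big\|\int_0^t\widetilde F\circ h_u\,\d u-\frac{ct}2\int F\,\d\mu\Big\|_{L^1(\m)}
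\le C(1+j)t^{1-\kappa},\qquad t\ge1.
$$
At a point $h_vy$ with $y\in\Omega$ and $v\in[0,1)$, the first integral equals
$\sum_{0\le t_p<t}F(T^py)+O(1)$. So this sum satisfies the same estimate in $L^1(\mu)$. The
case $F=1$ shows that it has $ct/2+O(t^{1-\kappa})$ terms, in the $L^1$ sense. The first
claim follows with $t=2P/c$. The second follows with $t=4P$, since $2c>1$.
\end{proof}

The next two lemmas provide many scales at which the primitive vectors are regularly
distributed.

\begin{Lemma}\label{lem_count}
Consider an axis-parallel rectangle in $[0,1]\times[0,N]$, of height $\eta$ and area
$A\ge(\log N)^{64}$. If $\sys_y(\eta/\sqrt A)\ge A^{-1/4}$, then it contains
$cA\big(1+O(A^{-1/64})\big)$ primitive vectors of $\Lat_y$.
\end{Lemma}

\begin{proof}
Apply $d_{\eta/\sqrt A}$. The rectangle becomes a square of side $R:=\sqrt A$ whose points have
norm at most $2N$. The lattice acquires a basis $e,e'$ with $R^{-1/2}\le|e|\le2$ and
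$|e'|\le2/|e|$. For a point $w=\alpha e+\beta e'$ of the square, set
$g(w):=\gcd(\alpha,\beta)$, with $g(0):=\infty$, and note that $|\beta|\le4N$. Comparing the
square with a union of fundamental parallelograms, one finds
$R^2d^{-2}\big(1+O(dR^{-1/2})\big)$ points with $d$ dividing $\alpha$ and $\beta$, for each
$d\le R^{1/2}$.

Let $D:=R^{1/8}$. We claim that $O(R^2\log N/D)$ points have $g>D$. The row $\beta=0$ has
$O(R^{3/2})$ points. Elsewhere, $g$ has a divisor in $(D,D^2]$ or a prime factor larger than
$D$. The first case gives $O(R^2/D)$ points. For the second, there are $O(R|e|)$ rows
$\beta=\mathrm{const}$, each with $O(R/|e|)$ consecutive values of $\alpha$. Each $\beta\ne0$
has $O(\log N)$ prime factors, and each of those exceeding $D$ divides $O(R/(|e|D))$ of these
values. This proves the claim.

Write $1_{\{g=1\}}$ by M\"obius inversion, and keep only the divisors $d\le\sqrt D$. The error
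is at most $\sqrt D$ where $g>D$. Elsewhere, it is at most the number of divisors of $g$ in
$(\sqrt D,D]$. Hence the square contains $6R^2/\pi^2+O(R^2\log N/\sqrt D)$ primitive points,
and $\log N/\sqrt D\le R^{-1/32}$.
\end{proof}

\begin{Lemma}\label{lem_scales}
Let $(\log N)^{256}\le K\le N^{1/400}$. For $y$ outside a set of measure $CN^{-\kappa}$, there
exist powers of two $H_0<\cdots<H_r$ in $[N^{2/3},N]$ such that $r\ge\kappa\log N/\log K$,
$H_{l+1}\ge K^8H_l$ and, for each $l$,
$$
\sys_y(16H_l)\ge1/4\qquad\hbox{and}\qquad\sys_y\ge K^{-1/16}\hbox{ on }[H_l/K^2,H_l].
$$
\end{Lemma}

\begin{proof}
Take $\lfloor\log N/(30\log K)\rfloor$ consecutive windows $[Y,K^{10}Y]$ in $[N^{2/3},N]$. Call
a window bad if $\sys_y<K^{-1/16}$ somewhere in it, and good otherwise. We may assume that
$a\ge N^{-1/2}$ and that $\theta$ is irrational. Let $k_i$ and $q_i$ be the partial quotients
and the denominators of the convergents of $\theta$.

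If $\sys_y(s)<K^{-1/16}$ in some window, a shortest vector has $q\ge1$ and
$q|m+q\theta|<K^{-1/8}$. By Legendre's theorem, $q=q_i$ for some $i\le C\log N$, and then
$|m+q\theta|>1/(2q_{i+1})$. It follows that $k_{i+1}>K^{1/8}/4$ and $q_i<as<2q_{i+1}$. So the
index $i$ accounts for at most $C\log k_{i+1}/\log K$ bad windows. If half of the windows are
bad, the product $\Pi$ of the $k_i>K^{1/8}/4$ with $i\le C\log N$ is therefore at least
$N^\kappa$. Given the previous partial quotients, $k_i=k$ has probability at most $2/k^2$
\cite{Khi64}. Hence the mean of $\sqrt\Pi$ is at most $(1+CK^{-1/16})^{C\log N}=O(1)$. So half
of the windows are good outside a set of measure $CN^{-\kappa}$.

In a good window, one has $\sys_y(s)\ge1/2$ for some $s\in[K^{9/2}Y,K^{11/2}Y]$. Indeed, a
unimodular lattice has at most one primitive vector shorter than $1$, up to sign. So otherwise
a single vector would be shorter than $1/2$ on this whole range, and shorter than $K^{-1/2}$
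at $s=K^5Y$. We select the power of two $H$ with $s/2<16H\le s$. It lies in $[K^4Y,K^6Y]$ and
has the required properties.
\end{proof}

We can now make Lemma \ref{lem_weak} quantitative. The proof gains a fixed factor at each
scale. This scheme is familiar from the work of A. Bufetov and B. Solomyak \cite{BS14} on
substitutions, but the gain comes here from the average over $\lambda$.

\begin{Lemma}[Twisted sums]\label{lem_twist}
If $\|f\|_{\rm Lip}\le1$, $\int f\,\d\mu=0$, $|\zeta|=1$ and $P\ge16$, then
$$
\Big\|\frac1P\sum_{p=1}^P\zeta^pf\circ T^p\Big\|_1\le CP^{-\kappa/\log\log P}.
$$
\end{Lemma}

\begin{proof}
We may take $P$ large. Let $N$ be the power of two in $[4P,8P)$, and let
$\phi:=|\arg\zeta|\in[0,\pi]$. If $\phi\le N^{-1/1000}$, cut the sum into blocks of length
$\lfloor N^{1/2000}\rfloor$. On each block $\zeta^p$ is constant up to $N^{-1/2000}$, and Lemma
\ref{lem_erg} concludes. Otherwise, set
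$$
K:=\max\big\{(\log N)^{256},\phi^{-2}\big\}\qquad\hbox{and}\qquad\vartheta:=K^{-1/256}.
$$

(i) \emph{Reduction.} For $x\in U:=[1-N^{-1/10},1]$, set
$e_j(x):=\zeta^{\#\{1\le i\le j\,\mid\,a_i\le x\}}$ and $\lambda:=x^2$. By \eqref{eq_Lip} and
Assumption \ref{ass_T}(i), the norm to be estimated is at most
$$
CN^{-1/10}+\frac1{\lambda P}\int_{\Omega_\lambda}
\Big|\sum_{p=1}^P\zeta^pf\circ T_\lambda^p\Big|\,\d\mu.
$$
The last sum differs from $\sum_{j=1}^Pe_j(x)f(T^jy)$ by at most $2J_P^{1-\lambda}(y)$, whose
mean is $O(PN^{-1/10})$. We average over $x\in U$, and we discard the $y$ with $t_P>4P$ and
those excluded in Lemma \ref{lem_scales}. Fix one of the remaining $y$. For an interval of
slopes $B\subset(0,N]$, set
$$
S_B(x):=\frac1{|B|}\sum_{j\le P,\;t_j\in B}e_j(x)f(T^jy).
$$
It is enough to show that the mean of $|S_{(0,N]}|^2$ on $U$ is $O(N^{-\kappa/\log\log N})$.
Let $\E_l\le1$ be the mean of $|S_B(x)|^2$ over $x\in U$ and over the dyadic intervals
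$B\subset(0,N]$ of length $H_l$. By convexity, it is enough to bound $\E_r$.

(ii) \emph{Separation.} Two distinct vectors $(a_j,a_jt_j)$ with slopes in a subinterval of
$(0,N]$ of length $H_l$ have abscissas more than $1/(128H_l)$ apart. Otherwise their heights
would differ by at most $H_l+N/H_l\le2H_l$, contradicting $\sys_y(16H_l)\ge1/4$.

(iii) \emph{Two blocks.} Write $H:=H_{l+1}$. Then $\E_{l+1}$ is the mean of
$\overline{S_B}S_{B'}$ over $U$ and over the pairs $B,B'$ of dyadic intervals of length $H_l$
lying in a common one of length $H$. Fix such a pair, with $B$ to the left of $B'$, and let
$\Gamma$ be the interval between them. Cut $U$ into intervals $I$ with $K/H\le|I|\le2K/H$, and
call $I$ exceptional if it contains some $a_j$ with $t_j\in B\cup B'$.

The function $|S_B|$ is constant between consecutive points $a_j$ with $t_j\in B$. By (ii),
these cells have length at least $1/(128H_l)$, except possibly the two cut by the ends of $U$.
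By (ii) again, the exceptional intervals occupy a proportion $O(KH_l/H)$ of each cell of at
least this length. So they contribute to the mean of $|S_B|^2$ on $U$ at most $1/K$ times this
mean, plus $N^{-1/2}$. The same holds for $B'$.

On any other interval $I$, the moduli $|S_B|$ and $|S_{B'}|$ are constant, and
$\overline{S_B}S_{B'}$ is a constant multiple of $\zeta^{\mathsf n(x)}$, where
$$
\mathsf n(x):=\#\{j\mid t_j\in\Gamma,~a_j\le x\}.
$$
Suppose that $|\Gamma|\ge\vartheta H$, and fix $x_0\in I$. Over a subinterval of $I$ of length
$2K^{1/4}/|\Gamma|$, the vectors with slope in $\Gamma$ fill a trapezoid. It lies between two
rectangles with the same base and with heights
$x_0|\Gamma|+O(N|I|)=x_0|\Gamma|(1+O(\vartheta))$. Their areas are close to $2K^{1/4}$, and
Lemma \ref{lem_count} applies to them thanks to Lemma \ref{lem_scales}. With
$v:=cx_0|\Gamma|$, we obtain
\begin{equation}\label{eq_linear}
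\mathsf n(x')-\mathsf n(x)=v(x'-x)\big(1+O(\vartheta)\big)+O(K^{1/4}),\qquad x,x'\in I.
\end{equation}

(iv) \emph{The case $K=\phi^{-2}$.} On each subinterval of $I$ of length $2\pi/(\phi v)$, the
function $\phi\,\mathsf n$ is within $O(\vartheta)$ of an affine function which increases by
$2\pi$, by \eqref{eq_linear}. This length is $O(\vartheta|I|)$. So the mean of
$\zeta^{\mathsf n}$ on $I$ is $O(\vartheta)$. For each $B$, only a proportion $O(\vartheta)$ of
the $B'$ are at distance less than $\vartheta H$ from $B$. Using
$2|S_BS_{B'}|\le|S_B|^2+|S_{B'}|^2$, we get
$$
\E_{l+1}\le C\vartheta\,\E_l+CN^{-1/2}.
$$
Since $r\ge\kappa\log N/\log K$, this gives $\E_r\le CN^{-\kappa}$.

(v) \emph{The case $K=(\log N)^{256}$.} Suppose that $|\Gamma|\ge H/4$. By \eqref{eq_linear}
and (ii), $\mathsf n$ has $q\ge\kappa K$ jumps inside $I$, all of size one and more than
$1/(128H)$ apart. Choose an interval of length $1/(128H)$ between each two consecutive jumps.
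On the union of these intervals, the integral of $\zeta^{\mathsf n}$ is a geometric sum. Since
$\phi\ge K^{-1/2}$, we find
$$
\Big|\int_I\zeta^{\mathsf n(x)}\,\d x\Big|
\le|I|-\frac1{128H}\Big(q-1-\frac2{|1-\zeta|}\Big)\le(1-\kappa)|I|.
$$
For each $B$, at least a third of the $B'$ are at distance at least $H/4$ from $B$. Hence
$$
\E_{l+1}\le(1-\kappa)\E_l+CN^{-1/2}.
$$
Since $r\ge\kappa\log N/\log\log N$, this gives $\E_r\le CN^{-\kappa/\log\log N}$.
\end{proof}

\begin{Theorem}[Rate of mixing of the BCZ map]\label{thm_rate}
There exist $C,\kappa>0$ such that, for all Lipschitz functions $f,g$ and all $n\ge16$,
$$
\bigg|\int g\cdot f\circ T^n\,\d\mu-\int g\,\d\mu\int f\,\d\mu\bigg|
\le C\,\|f\|_{\rm Lip}\|g\|_{\rm Lip}\;n^{-\kappa/\log\log n}.
$$
\end{Theorem}

\begin{proof}
We may assume that $n$ is large, that $f$ and $g$ are real with norms at most $1$, and that $f$
has mean zero. Let $\gamma(j):=\int f\cdot f\circ T^j\,\d\mu$, and let $\sigma_f$ be the
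spectral measure of $f$. By Lemma \ref{lem_twist},
$$
\frac1P\sum_{|j|<P}\Big(1-\frac{|j|}P\Big)\gamma(j)^2
=\int\Big\|\frac1P\sum_{p=1}^P\zeta^pf\circ T^p\Big\|_2^2\,\d\sigma_f(\zeta)
\le CP^{-\kappa/\log\log P}.
$$
By the Cauchy--Schwarz inequality, there is thus $\kappa_0\in(0,1)$ such that
$$
\frac1M\sum_{|j|\le M}|\gamma(j)|\le CM^{-\kappa_0/\log\log M},\qquad M\ge16.
$$

We apply \eqref{eq_key} with $k=1$, $f_0=g$, $f_1=f$ and
$$
P:=\lfloor\sqrt n\rfloor,\qquad M:=\lfloor n^\alpha\rfloor,\qquad
\tau:=M^{\kappa_0/(3\log\log M)},
$$
where $\alpha>0$ is a small absolute constant. The last term in \eqref{eq_key} is $O(1/\tau)$.
Lemma \ref{lem_com} and \eqref{eq_Lip} give $\mathrm{Err}=O(n^{\alpha-1/2})$. Lemma
\ref{lem_erg} gives $\Sigma=O(M^3P^{-\kappa})=O(n^{-\alpha})$.

It remains to bound $\mu\{J(s+\tau)=J(s)\}$ for $s\le L$. The abscissas $x>0$ with
$1-(s+\tau)/n<x^2\le1-s/n$ contain an interval $I\subset[1/2,1]$ of length $\tau/(2n)$. A
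primitive vector in the rectangle $I\times(0,n/2]$ has slope $t_j\in(0,n]$, so that
$1\le j\le n$ and $J(s+\tau)>J(s)$. This rectangle has area $A=\tau/4\ge(\log n)^{64}$. By Lemma
\ref{lem_count}, it contains a primitive vector unless $\sys_y(u)<\eta$, where
$u:=n/(2\sqrt A)\ge1$ and $\eta:=A^{-1/4}$. In that event, either $a<\eta/u$, or some
$q\in[1,au\eta]$ satisfies $\mathrm{dist}(q\theta,\Z)<\eta/(au)$. So the event has measure at
most $3\eta^2=O(\tau^{-1/2})$. We conclude that $|\I|=O(\tau^{-1/4})$, which is the claim.
\end{proof}

We know of no earlier rate of mixing, or of weak mixing, for the BCZ map. Theorem
\ref{thm_rate} falls short of a power law because of step (v) in Lemma \ref{lem_twist}: Lemma
\ref{lem_count} finds primitive vectors only in rectangles of polylogarithmic area. Some
restriction of this kind is needed for a bound valid in every rectangle, since the set of
primitive vectors has arbitrarily large holes. Whether the correlations decay polynomially, and
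whether the BCZ map has Lebesgue spectrum like the smooth time changes of \cite{FU12}, are
questions that we leave open.

%--------------------------------------------------------------------------------------
\end{document}
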